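\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\rm def}{=}}

\begin{document}

\title[Multipliers and invariant densities]
{Growth of multipliers and invariant densities\\ for unimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a power of the logarithm, how fast the multipliers of
periodic orbits of an S-unimodal map must grow to force an absolutely
continuous invariant probability measure. Growth like $n(\log n)^\gamma$ in
the period $n$ suffices for $\gamma>3$, whatever the order of the critical
point. Growth like $n(\log n)^\theta$ with $\theta<1/2$ does not suffice, even
for quadratic maps. Earlier criteria in terms of periodic orbits required
exponential growth.
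\end{abstract}

\maketitle

\section{Introduction and main results}

We ask how much expansion along periodic orbits makes an interval map preserve
an absolutely continuous probability measure, or \emph{acip}. Let $I$ be a
compact interval with $0$ in its interior, and let $f\colon I\to I$ be a $C^1$
map with $f(\partial I)\subset\partial I$ whose only critical point is $0$. We
call $f$ \emph{S-unimodal} if it is $C^3$ with negative Schwarzian derivative
on $I\setminus\{0\}$ and if, near $0$,
\[
   f(x)=f(0)-|\phi(x)|^\ell
\]
for a real number $\ell>1$ and a $C^2$ diffeomorphism $\phi$ fixing $0$.

\subsection{Main results}

Write $v\eqdef f(0)$ for the critical value, and for $n\ge1$ put
\[
   \lambda_n=\lambda_n(f)\eqdef\min\{|Df^n(p)|\colon p\in I,\ f^n(p)=p\}.
\]
If $\lambda_n\to\infty$, then every periodic orbit is repelling.

The role of expansion along the critical orbit is well understood. The
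exponential condition of Collet and Eckmann~\cite{CE} was weakened to a
summability condition by Nowicki and van Strien~\cite{NvS}. Bruin, Shen and
van Strien~\cite{BSS} then showed that no rate is needed: an acip exists as
soon as $\liminf_n|Df^n(v)|$ exceeds a large constant (see~\cite{BRSS} for
several critical points).

For periodic orbits, Keller~\cite{Ke} proved that exponential growth of
$\lambda_n$ gives an acip. By Nowicki and Sands~\cite{NS} such growth is
equivalent to the Collet--Eckmann condition, and Rivera-Letelier~\cite{RL}
treated multimodal maps. To our knowledge, it has remained open whether any
subexponential rate suffices and whether, in analogy with~\cite{BSS}, the
condition $\lambda_n\to\infty$ alone does. We answer both questions.

\begin{theorem}\label{t.exist}
Let $f$ be S-unimodal. If there are $c>0$ and $\gamma>3$ such that
$\lambda_n(f)\ge c\,n(\log n)^\gamma$ for all $n\ge1$, then $f$ has an acip.
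\end{theorem}

Let $f_\alpha(x)\eqdef\alpha-x^2$ act on the interval $I_\alpha$ of points
with bounded orbit. We call $\alpha\in(1,2)$ a \emph{Misiurewicz parameter} if
$0$ is strictly preperiodic for $f_\alpha$.

\begin{theorem}\label{t.example}
Let $0<\theta<1/2$. Every neighborhood of a Misiurewicz parameter contains
parameters $\alpha$ of each of the following two kinds.
\begin{enumerate}
\item[1.] For some $c>0$ we have $\lambda_n(f_\alpha)\ge c\,n(\log n)^\theta$
for all $n$, and $f_\alpha$ has no acip.
\item[2.] For some $c>0$ we have $\lambda_n(f_\alpha)\ge c\,n^2$ for all $n$,
and $\liminf_n|Df_\alpha^n(f_\alpha(0))|=0$.
\end{enumerate}
\end{theorem}

\begin{corollary}
The condition $\liminf_n n^{-\beta}\lambda_n(f)>0$ forces an acip for all
S-unimodal maps $f$ if and only if $\beta>1$.
\end{corollary}

Part~2 of Theorem~\ref{t.example} shows that the hypothesis of
Theorem~\ref{t.exist} does not imply that of~\cite{BSS}. We do not decide the
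logarithmic exponents in $[1/2,3]$.

Both theorems turn on returns to the critical point that are close to a
saddle-node bifurcation. Such a return has no real fixed point, so the
multipliers do not exclude it. They do limit the time that orbits spend in it.
Quadratic maps with only repelling periodic orbits and no acip go back to
Johnson~\cite{Jo} and Hofbauer and Keller~\cite{HK}. The use of almost
saddle-nodes for this purpose is due to Bruin~\cite{Br}, see also~\cite{BT}.
What we add to that construction is control of all the multipliers.

Section~\ref{s.dist} contains the distortion estimates and describes almost
saddle-node returns, which we call gates. In Section~\ref{s.returns} we show
that first entries near the critical point have large Koebe space, and that
every return either expands strongly or belongs to a gate. In
Section~\ref{s.time} we bound the duration of a gate by closing a periodic
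orbit through it. Theorem~\ref{t.exist} is deduced in Sections~\ref{s.growth}
and~\ref{s.acip}, and Theorem~\ref{t.example} is proved in
Section~\ref{s.examples}.

\section{Distortion and gates}\label{s.dist}

After a linear change of coordinate we have $|\phi'(0)|=1$. Put
\[
   \|x\|\eqdef(v-f(x))^{1/\ell},\qquad U(r)\eqdef\{x\colon\|x\|<r\},\qquad
   L(r)\eqdef\log(1/r),
\]
and let $B(z,r)\eqdef(z-r,z+r)$ and $B(r)\eqdef B(0,r)$. The letters $c$ and
$C$ denote positive constants whose values may change. We write $X\asymp Y$
for $cX\le Y\le CX$. We have $|f'(x)|\asymp\|x\|^{\ell-1}$ on $I$, and near $0$
\begin{equation}\label{e.local}
   \|x\|=|x|e^{O(|x|)},\quad |f'(x)|=\ell|x|^{\ell-1}e^{O(|x|)},\quad
   |f''(x)|\le C|x|^{\ell-2}.
\end{equation}
Thus $B(r/2)\subset U(r)\subset B(2r)$ for small $r$.

We write $x_i=f^i(x)$ for the orbit of $x=x_0$. An \emph{inverse branch of
order $n$} on an open interval $W$ is a diffeomorphism $h$ from $W$ into $I$
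with $f^n\circ h=\mathrm{id}$. If $n\ge1$, then $h$ omits the value $0$. We
say that $W\ni x_n$ \emph{pulls back} along $x_0,\dots,x_n$ if there is such a
branch with $h(x_n)=x_0$. The next lemma collects standard facts.

\begin{lemma}\label{l.koebe}
Let $f$ be S-unimodal.
\begin{enumerate}
\item[1.] Let $h$ be an inverse branch on $B(z,\rho)$, and let
$|y-z|=\vartheta\rho$ with $\vartheta<1$. Then
\[
   \frac1{(1+\vartheta)^2}\le\frac{|h'(y)|}{|h'(z)|}\le\frac1{(1-\vartheta)^2},
   \qquad\frac{|h''(y)|}{|h'(y)|}\le\frac2{(1-\vartheta)\rho}.
\]
If $h$ has positive order, then also
\[
   |h'(z)|\le\frac{2|h(z)|}\rho,\qquad
   (1-\vartheta)^2\le\frac{|h(y)|}{|h(z)|}\le\frac1{(1-\vartheta)^2}.
\]
\item[2.] Let $x_0,\dots,x_n$ lie in a fixed compact subset of the interior of
$I$, and let $W\ni x_n$ be an open interval. If
\[
   |W|\sum_{i<n}\frac1{|x_i|\,|Df^{n-i}(x_i)|}
\]
is less than a small constant, then $W$ pulls back with distortion at most $2$.
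\item[3.] Suppose that all periodic orbits are repelling, and let $V$ be a
neighborhood of $0$. Then there are $c,\chi>0$ such that
$|Df^n(x)|\ge ce^{\chi n}$ whenever $x_0,\dots,x_{n-1}\notin V$. The constants
can be chosen uniformly for maps $C^1$ close to $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first line of part~1 is the Koebe principle, and follows from the
concavity of $|h'|^{-1/2}$. It shows that the image of $h$ contains
$B(h(z),\rho|h'(z)|/2)$, which gives the bound on $|h'(z)|$. For the last
estimate, apply this bound at every point between $z$ and $y$ and integrate.
Part~2 follows by induction from $|f''(x)/f'(x)|\le C/|x|$. Part~3 is the
theorem of Misiurewicz and Ma\~n\'e, see~\cite[Chapter~III]{dMvS}.
\end{proof}

Let $h$ be a decreasing inverse branch of order $q-1$ on $B(\rho)$ with
$v\in h((0,\rho/8])$. Put
\[
   s\eqdef|h'(0)|^{1/(\ell-1)},\qquad J\eqdef f^{-1}(h(B(\rho/4))),\qquad
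   g\eqdef f^q|_J=h^{-1}\circ f.
\]
We always assume that $s$ and $s/\rho$ are small. Then $J$ is a small interval
around $0$, and $g$ has a positive minimum at $0$. By Lemma~\ref{l.koebe}
and~\eqref{e.local}, for $y\in J$ we have
\begin{equation}\label{e.g}
   g(y)-g(0)=\frac{|y|^\ell}{s^{\ell-1}}\,e^{O(|y|+g(y)/\rho)},\qquad
   |g'(y)|=\ell\,\frac{|y|^{\ell-1}}{s^{\ell-1}}\,e^{O(|y|+g(y)/\rho)},
\end{equation}
and both exponential factors lie in $[1/2,2]$. We call $g$ a \emph{gate} of
\emph{period} $q$ and \emph{size} $s$ if $g(y)>y$ on $J$. We use the same name
in the mirror situation, where $h$ is increasing and $g(0)<0$. It differs only
in signs, and we will not treat it separately.

Put $\eta\eqdef8^{-1/(\ell-1)}$ and $\bar s\eqdef s/\eta$, and for $y\ge g(0)$
define
\[
   \omega(y)\eqdef
   \begin{cases}g(y)-y&\text{if }y\le\bar s,\\ y\log(y/s)&\text{if }y>\bar s.
   \end{cases}
\]
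The part of the next lemma that concerns $y\le\bar s$ is a version of the
classical estimates for almost parabolic maps.

\begin{lemma}\label{l.gate}
Every gate has the following properties.
\begin{enumerate}
\item[1.] We have $g(0)\ge\eta s/2$, and $g(y)\ge4y$ for $y\in J$ with
$y\ge\bar s$.
\item[2.] If $y\ge g(0)$ and $y,\dots,g^{j-1}(y)\in J$, then
\[
   Dg^j(y)\asymp\frac{\omega(g^j(y))}{\omega(y)}\ge\frac c{(j+1)^2}.
\]
If moreover $y>\bar s$, then $\ell^j\le CL(s)$.
\item[3.] If $g(0)\le\bar s$, then $\omega\le Cs$ on $[g(0),\bar s]$ and
$\omega\asymp s$ on $[g(0),g^2(0)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~1 follows from~\eqref{e.g} and $g(\eta s)>\eta s$.

Suppose that $g(0)\le\bar s$, and put $u(y)=g(y)-y$. Then
$g(\bar s)\le17\bar s$. On $[\eta s/4,20\bar s]$ we have $0<u\le Cs$,
$g'\asymp1$, and $|g''|\le C/s$. Since $u(g(y))=g(g(y))-g(y)$, for
$g(0)\le y\le\bar s$ we get
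\[
   u(g(y))=g'(y)\,u(y)\,e^{O(u(y)/s)}.
\]
Along an orbit in this range the values of $u$ add up to at most $Cs$. Also
$u\asymp\omega\asymp s$ on $(\bar s,17\bar s]$. This gives the formula for
$Dg^j(y)$ as long as $g^{j-1}(y)\le\bar s$.

In the same range, $0<u(y\pm t)\le u(y)\pm tu'(y)+Ct^2/s$ for
$0\le t\le\eta s/4$. Taking $t=c\sqrt{su(y)}$ gives
$|g'(y)-1|\le C\sqrt{u(y)/s}$. Hence
\[
   \sqrt{s/u(g(y))}\le\sqrt{s/u(y)}+C,
\]
which yields $u(g^j(y))\ge c\,u(y)/(j+1)^2$.

For part~3, note that on $[0,g(0)]$ we have
$u(y)\ge g(0)-y+y^\ell s^{1-\ell}/2\ge cs$. Integrating the formula for $g'$
in~\eqref{e.g} over $[y,g(y)]$ gives $u(g(y))\ge cs$.

Finally, let $y>\bar s$ and $y\ge g(0)$. By~\eqref{e.g},
\[
   g'(y)=\ell\,\frac{g(y)}y\,e^{O(y+g(y)/\rho+g(0)/g(y))}.
\]
By part~1 the errors have bounded sum along the orbit, so
$Dg^j(y)\asymp\ell^jg^j(y)/y$. The function $t(y)=\log(y/s)$ satisfies
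\[
   \ell t(y)-\log2\le t(g(y))\le\ell t(y)+\log3,\qquad
   t(y)\ge\frac{\log8}{\ell-1}.
\]
Hence $t(g^j(y))\asymp\ell^jt(y)$. As $\omega$ increases beyond $\bar s$, this
proves part~2 for $y>\bar s$. The general case follows by cutting the orbit at
its first point beyond $\bar s$.
\end{proof}

\section{First entries and returns}\label{s.returns}

From here to the end of Section~\ref{s.acip}, the map $f$ satisfies the
hypothesis of Theorem~\ref{t.exist}. All its periodic orbits are then
repelling, and for some $c_0>0$ we have
\[
   \lambda_n\ge a(n)\eqdef c_0\,n(\log(n+1))^\gamma\quad\text{for all }n\ge1.
\]
By Misiurewicz~\cite{Mi}, an S-unimodal map with only repelling periodic
orbits and a non-recurrent critical point has an acip. So we assume that $0$
is recurrent. Then $X\eqdef[f(v),v]$ is an invariant neighborhood of $0$
contained in the interior of $I$.

For small $R$ and $t\ge1$ we have
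\begin{equation}\label{e.time}
   x,\,f^t(x)\in B(R)\quad\Longrightarrow\quad t\ge cL(R).
\end{equation}
Otherwise $|Df^t|\le C^tR^{\ell-1}\le1/4$ on $B(2R)$, and $f^t$ has an
attracting fixed point there.

\subsection{Koebe space}

Put $\Lambda(r)\eqdef L(r)(\log L(r))^{3/2}$. The following proposition
replaces the backward contraction property of~\cite{BRSS}. Its proof uses
Przytycki's method of shrinking neighborhoods~\cite{Pr}.

\begin{proposition}\label{p.space}
Let $r$ be small. If $x_0,\dots,x_{t-1}\notin U(r)$ and $x_t\in U(r)$, then
$B(\Lambda(r)r)$ pulls back along $x_0,\dots,x_t$.
\end{proposition}

\begin{proof}
Write $L=L(r)$ and $\Lambda=\Lambda(r)$, and fix a large constant $A$. For
$m\ge1$ put $\delta_m=A\Lambda/a(m)$ if $f^m(0)\in B(2\Lambda r)$, and
$\delta_m=0$ otherwise. By~\eqref{e.time}, the $j$-th index with $\delta_m>0$
is at least $cjL$. Hence for small $r$
\[
   \sum_m\delta_m\le\frac{CA\Lambda}{L(\log L)^{\gamma-1}}\le1.
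\]
Put $R_m=\Lambda r(2-\delta_1-\dots-\delta_m)\ge\Lambda r$. We show by
induction on $m\le t$ that $B(R_m)$ pulls back along $x_{t-m},\dots,x_t$.

Let $h$ be the branch of order $m-1$ on $B(R_{m-1})$. It suffices to show that
$v\notin h(B(R_m))$. Suppose otherwise. Then $\delta_m>0$, and $h(B(R_m))$
contains both $v$ and $f(y)$, where $y=x_{t-m}$. By Lemma~\ref{l.koebe},
\[
   \|y\|^\ell\le|h(B(R_m))|\le\frac{8\Lambda r|h'(0)|}{\delta_m}
   =\frac{8r\,a(m)|h'(0)|}A.
\]
Since $\|f^m(y)\|<r\le\|y\|$, there is $p$ between $0$ and $y$ with
$\|f^m(p)\|=\|p\|$. Then $f(p)$ is fixed by $f^m$, and
\[
   \lambda_m\le|Df^{m-1}(f(p))|\,|f'(f^m(p))|
   \le\frac{C\|y\|^{\ell-1}}{|h'(0)|}\le\frac{8C}A\,a(m).
\]
This is impossible for $A>8C$.
\end{proof}

\subsection{Fast and slow returns}

Suppose that $x\in U(r)$ first returns to $U(r)$ at time $t\ge1$. By
Proposition~\ref{p.space} there is an inverse branch $h$ on $B(\Lambda(r)r)$
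along $x_1,\dots,x_t$. We call $s=|h'(0)|^{1/(\ell-1)}$ the \emph{size} of the
return. Note that $|Df^t(x)|\asymp(|x|/s)^{\ell-1}$. Put
\[
   K_0\eqdef2^{\ell+6}/\eta^2,\qquad K_1\eqdef8K_0/\eta.
\]

\begin{lemma}\label{l.slow}
Let $K\ge K_0$, and let $r$ be small in terms of $K$. Suppose that a return to
$U(r)$ has time $q$ and size $s\ge r/K$. Then its branch $h$ defines a gate
$g$, with $s\le4r/\eta$ and $B(2Kr)\subset J$. We have $\|g(y)\|>\|y\|$ on
$B(2Kr)$, and
\begin{equation}\label{e.away}
   f^i(B(Kr))\cap B(Kr)=\emptyset\quad\text{for }0<i<q.
\end{equation}
\end{lemma}

\begin{proof}
Let $x$ be the returning point. The set $f(B(2Kr))$ lies within distance
$C(Kr)^\ell\le CK^{2\ell-1}rs^{\ell-1}$ of $x_1=h(x_q)$. By
Lemma~\ref{l.koebe} it is contained in $h(B(Ar))$ for some $A=A(K)$. So
$g=h^{-1}\circ f$ maps $B(2Kr)$ into $B(Ar)$, with $|g'|\le C(K)$.

If $\|g(y)\|=\|y\|$ for some $y\in B(2Kr)$, then $f(y)$ is a fixed point of
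$f^q$ with multiplier at most $C(K)$ in modulus. For small $r$ this
contradicts~\eqref{e.time}. Hence $\|g(y)\|>\|y\|$ on $B(2Kr)$, and $g$ has
constant sign there, say positive. If $0$ were a maximum of $g$, then
$\|y\|=r$ would give $\|g(y)\|\le\|g(x)\|<r$. So $0$ is a minimum,
$g(0)\le g(x)<2r$, and~\eqref{e.g} holds.

If $\eta s>4r$, then~\eqref{e.g} gives $g(4r)<3r$, which is false. Thus
$s\le4r/\eta$ and $\bar s<Kr$. Beyond $\bar s$, the inequality $g(y)>y$
follows from~\eqref{e.g}. So $g$ is a gate.

For $0<i<q$ we have $f^i=h_i\circ g$, where $h_i=f^{i-1}\circ h$ is an inverse
branch of positive order on $B(\Lambda(r)r)$. If~\eqref{e.away} fails, then
Lemma~\ref{l.koebe} gives $|h_i'|\le CK/\Lambda(r)$ on $B(Ar)$. Then
$|Df^i|\le1/4$ on $B(2Kr)$, and $f^i$ has an attracting fixed point.
\end{proof}

By~\eqref{e.away}, all returns to $U(r)$ of size at least $r/K$ have the same
time. Their branches all cover $v$, so they coincide. These returns are
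therefore exactly those of the points $x\in U(r)$ with $g(x)\in U(r)$.

Call $r$ \emph{regular} if every return to $U(r)$ has size less than $r/K_0$.
For small $r$,
\begin{equation}\label{e.regular}
   \text{at least one of $r$ and $K_1r$ is regular.}
\end{equation}
Indeed, otherwise apply Lemma~\ref{l.slow} to $r$ with $K=2K_1$, and to $K_1r$
with $K=K_0$. By~\eqref{e.away} the two gates have the same period, and hence
the same size $s$. But then $s\le4r/\eta<K_1r/K_0\le s$.

Given $K$, call a return to $U(r)$ \emph{slow} if its size is at least $r/K$,
and \emph{fast} otherwise. A return that decreases $\|\cdot\|$ is fast. A
sequence of consecutive returns ending at a point $y$ is \emph{incomplete} if
its last return is slow and $g(y)\in U(r)$. Otherwise it is \emph{complete}.

\begin{lemma}\label{l.shell}
For each $M\ge2$ there are $\kappa>0$ and $K\ge K_0$ such that the following
holds for every small regular $r$. Let $x_0,x_n\in U(r)$ and
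$x_0,\dots,x_{n-1}\notin U(r/M)$, and divide this orbit into returns to $U(r)$.
\begin{enumerate}
\item[1.] If the sequence is incomplete and ends with exactly $m$ slow
returns, then $|Df^n(x_0)|\ge\kappa m^{-2}$.
\item[2.] If it is complete, then $|Df^n(x_0)|\ge\kappa$ and $B(x_n,\kappa r)$
pulls back.
\item[3.] If its last return is fast, then
$|Df^n(x_0)|\ge\max\{1,\lambda_n/13\}$ and $B(4r)$ pulls back.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first a run of $j\ge1$ slow returns starting at $x\notin U(r/M)$.
Passing to the other point with the same image if necessary, we assume $x>0$.
As $s<r$, Lemma~\ref{l.gate} gives, for $y\in[x/2,x]$,
\begin{equation}\label{e.run}
   Dg^j(y)\ge c(M)\,\frac{\omega(g^j(y))}{\omega(g(y))}\ge c(M)j^{-2}.
\end{equation}
Suppose that the run is complete. Then $g^j(x)\ge2\bar s$, since
otherwise~\eqref{e.g} and regularity give $g^{j+1}(x)\le2^{\ell+5}\bar s<r/2$.
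So $Dg^j(x)\ge c(M)$.

The inverse branch of $g^j$ along the run is defined on
$(g^j(0),\Lambda(r)r/4)$. We claim that $g^j(x)-g^j(0)\ge c(M)r$. If
$x\ge g(0)$, this follows from $g^j(0)\le g^{j-1}(x)\le g^j(x)/2$. If
$x<g(0)$, then $g^{j+1}(y)\ge g^j(x)\ge2\bar s$ for $y\in[x/2,x]$. So
$\omega(g^j(y))\ge cs$, and the quotient in~\eqref{e.run} is bounded below.
Integrating over $[x/2,x]$ proves the claim.

Thus there is $\kappa_0\in(0,1)$, depending on $M$ but not on $K$, with the
following properties. A run of $j$ slow returns has derivative at least
$\kappa_0j^{-2}$. A complete run has derivative at least $\kappa_0$, and the
ball of radius $\kappa_0r$ around its last point pulls back. Put
$\kappa=\kappa_0^2/8$. By Lemma~\ref{l.koebe}, the concentric ball of radius
$\kappa r$ pulls back into $B(3r)$.

For a fast return of $x\notin U(r/M)$, the interval $h(B(4r))$ has length at
most $9r^\ell K^{1-\ell}$, whereas $v-x_1\ge(r/M)^\ell$. So for large $K$ the
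interval $B(4r)$ pulls back to an interval around $x$ of length at most
$Cr(M/K)^{\ell-1}$. The derivative of the return is at least
$c(K/M)^{\ell-1}$. Fix $K$ so that this length is less than $\kappa r$ and
this derivative exceeds $1/\kappa_0$.

A run of slow returns followed by a fast return is complete. Multiplying
derivatives and pulling back from the end, we obtain all the assertions except
the bound by $\lambda_n/13$. In the situation of part~3 the resulting branch
maps $B(4r)$ into $B(3r)$, so it has a fixed point there. Comparing its
derivatives at this point and at $x_n\in B(2r)$ gives the remaining bound.
\end{proof}

Using~\eqref{e.regular}, fix small regular radii $r_0>r_1>\cdots$ with
$2\le r_k/r_{k+1}\le2K_1$. We apply Lemma~\ref{l.shell} to them with $M=2K_1$.

\begin{lemma}\label{l.scales}
Let $r\le r_0$, $n\ge1$, and $x_0,\dots,x_{n-1}\notin U(r)$. The following
hold with constants independent of $r$.
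\begin{enumerate}
\item[1.] If $x_n\in U(r)$, then $|Df^n(x_0)|\ge c$.
\item[2.] In all cases $|Df^n(x_0)|\ge r^Cn^{-2}$.
\item[3.] Suppose that $x_n=0$ and that $B(16K_1r_k)$ does not pull back. Then
there is $i<n$ with $x_i\in U(r_k)$ and $|x_i|\,|Df^{n-i}(x_i)|\le CL(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{1)} Up to the first entry to $U(r_0)$, use Lemma~\ref{l.koebe}(3). For
$r_k>r$, consider the orbit from the first entry to $U(r_k)$ to the first
entry to $U(\max\{r_{k+1},r\})$. It is either trivial or ends with a fast
return to $U(r_k)$. So its derivative is at least $1$.

For the other two parts we use the following decomposition, with $k=0$ in
part~2. Let $i_1$ be the last time before $n$ at which the orbit is in
$U(r_k)$. Given $i_\nu$, let $l_\nu$ be the largest $l$ with
$x_{i_\nu}\in U(r_l)$. Let $i_{\nu+1}$ be the last time before $n$ at which
the orbit is in $U(r_{l_\nu+1})$. This gives $i_1>\dots>i_p$ with
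$p\le CL(r)$, and we put $i_{p+1}=-1$. The orbit from time $i_{\nu+1}+1$ to
time $i_\nu$ consists of a first entry to $U(r_{l_\nu})$, followed by a
sequence of returns as in Lemma~\ref{l.shell}.

\textbf{2)} If that sequence is complete, put $m_\nu=1$. Otherwise let $m_\nu$
be the number of slow returns at its end, and let $q$ be the period of the
gate. Then $m_\nu q\le i_\nu-i_{\nu+1}$. Also $q\ge n-i_\nu$, because $i_\nu$
is the last visit to $U(r_{l_\nu})$ before $n$. In both cases
$m_\nu\le(n-i_{\nu+1})/(n-i_\nu)$, so that $\prod_\nu m_\nu\le n+1$.

For $\nu<p$, the first entry is part of the return of $x_{i_{\nu+1}}$ to
$U(r_{l_\nu})$. By regularity its derivative is at least $cr_{l_\nu}^{1-\ell}$.
As $|f'(x_{i_\nu})|\ge cr_{l_\nu}^{\ell-1}$, the derivative from time
$i_{\nu+1}+1$ to time $i_\nu+1$ is at least $cm_\nu^{-2}$. For $\nu=p$ it is
at least $cr^{\ell-1}m_p^{-2}$, by part~1. After time $i_1$, or on the whole
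orbit if $p=0$, use Lemma~\ref{l.koebe}(3). The product of these bounds is at
least $c^{p+1}r^{\ell-1}(n+1)^{-2}$, which proves part~2.

\textbf{3)} Here $p\ge1$ by Proposition~\ref{p.space}. All the sequences are
complete, since the next return of $x_{i_\nu}$ to $U(r_{l_\nu})$ lands at $0$.
By Lemmas~\ref{l.shell} and~\ref{l.koebe}, the ball
$B(x_{i_\nu},\kappa r_{l_\nu}/2)$ pulls back along the returns into
$B(8r_{l_\nu})$. By Proposition~\ref{p.space} it pulls back further, to time
$i_{\nu+1}+1$. Hence $B(x_{i_\nu+1},c|x_{i_\nu}|^\ell)$ also pulls back to
that time.

Put $E=\min_\nu|x_{i_\nu}|\,|Df^{n-i_\nu}(x_{i_\nu})|$ and $W=B(16K_1r_k)$. By
Proposition~\ref{p.space}, $W$ pulls back to time $i_1+1$ with distortion at
most $9$. Suppose that it pulls back to time $i_\nu+1$ with distortion at most
$20$. The interval obtained has length at most $C|x_{i_\nu}|^\ell/E$. So, for
large $E$, it pulls back to time $i_{\nu+1}+1$ with additional distortion at
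most $1+C/E$. If $E$ exceeded a large multiple of $L(r)$, then $W$ would pull
back to time $0$, contrary to assumption.
\end{proof}

\section{The duration of a gate}\label{s.time}

In this section we bound the time needed to cross a gate by finding a periodic
orbit that crosses it and has a small multiplier. Put
\[
   \tau(r)\eqdef r^{-1}L(r)^{2-\gamma}.
\]

\begin{proposition}\label{p.time}
Let $g$ be the gate of Lemma~\ref{l.slow}, and let $N$ be the least integer
with $g^N(0)>\bar s$. If $N\ge3$, then $Nq\le C\tau(s)$.
\end{proposition}

\begin{proof}
Write $L=L(s)\asymp L(r)$. Extend $h$ to the largest possible interval
$B(\rho)$ with $\rho\le8r_0$. By~\eqref{e.g} the extension still defines a
gate. Put $h_i=f^{i-1}\circ h$ for $0<i<q$. By~\eqref{e.away} and
Lemma~\ref{l.koebe},
\begin{equation}\label{e.avoid}
   |h_i(0)|\ge Kr/2\qquad\text{and}\qquad h_i(B(\rho/4))\cap U(r)=\emptyset.
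\end{equation}

We first find $y\in(\bar s,\rho/4)$ and $m\ge1$ such that
\begin{equation}\label{e.target}
   f^m(y)=0,\qquad y,\dots,f^{m-1}(y)\notin U(r),\qquad y\,|Df^m(y)|\le CL.
\end{equation}
Suppose that $\rho<8r_0$. Choose $k$ with $8r_k\le\rho<16K_1r_k$, and apply
Lemma~\ref{l.scales}(3) to the orbit $h_1(0),\dots,h_{q-1}(0),0$. Let $y$ be
the positive point with the same image as the point obtained.
By~\eqref{e.avoid} we have $y\ge Kr/4>\bar s$.

Suppose now that $\rho=8r_0$. Then take for $y$ a fixed positive iterated
preimage of $0$ in $U(r_0)$. Such preimages exist. Indeed, a point $x$ of the
critical orbit close to $0$ later enters $U(\|x\|)$, and the branch given by
Proposition~\ref{p.space} sends $0$ into $B(4|x|)$.

Pull $y$ back by the increasing branch of $g$ until we reach a point
$x\in[g(0),g^2(0))$, with $g^j(x)=y$. Then $j\ge N-2$ and
$\eta s/2\le x\le\bar s$. Put $n=jq+m$. By Lemma~\ref{l.gate}
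and~\eqref{e.target},
\[
   |Df^n(x)|\le C\,\frac{y\log(y/s)}s\,|Df^m(y)|\le\frac{CL^2}s.
\]
By~\eqref{e.avoid} and~\eqref{e.target}, the orbit of $x$ avoids $U(\eta s/4)$
until it hits $0$ at time $n$. Proposition~\ref{p.space} gives an inverse
branch $H$ of order $n$ with $H(0)=x$. By Lemma~\ref{l.koebe} we have
$|H'|\le C/\Lambda(\eta s/4)$ on $B(2\bar s)$. So $H$ has a fixed point in
$B(2\bar s)$, and
\[
   a(n)\le\lambda_n\le2|Df^n(x)|\le CL^2/s.
\]
It follows that $n\le C\tau(s)$. Finally, $Nq\le3jq\le3n$.
\end{proof}

\section{Proof of the main results}

We first show that an orbit starting outside $U(r)$ reaches the scale
$\Lambda(r)r$ within time $C\tau(r)$. This gives an expanding induced map with
integrable inducing time. The examples in Section~\ref{s.examples} use only
Section~\ref{s.dist}.

\subsection{Reaching a larger scale}\label{s.growth}

\begin{proposition}\label{p.growth}
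There is $C_*$ with the following property. For every small $r$ and every
$x\in X\setminus U(r)$ there is $t$ with $1\le t\le C_*\tau(r)$ such that
$B(x_t,\Lambda(r)r/120)$ pulls back along $x_0,\dots,x_t$.
\end{proposition}

\begin{proof}
Put $T=C_*\tau(r)$, so that $T\le1/r$ for small $r$. If the orbit enters
$U(r)$ by time $T$, apply Proposition~\ref{p.space}. So assume that it does
not. By Lemma~\ref{l.scales}(2), every part of the orbit up to time $T$ has
derivative at least $r^{C_1}$, where $C_1$ depends only on $f$.

Fix an integer $Q\ge4(C_1+3)$. We will choose $M$ large in terms of $Q$, and
then $C_*$ large in terms of $M$. By~\eqref{e.regular} there are regular radii
$R_0>R_1>\cdots$, small in terms of $M$, with $M/K_1\le R_k/R_{k+1}\le M$. Let
$k_*$ be the first index with $R_{k_*}\le r$, and put
$T_k=T(R_{k_*}/R_k)^{1/2}$. The function $\tau(R)\sqrt R$ is decreasing for
small $R$. Hence for small $r$ and $k<k_*$,
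\begin{equation}\label{e.Tk}
   T_k\ge C_*M^{-1/2}\tau(R_k)\qquad\text{and}\qquad T_k\ge r^{-1/3}.
\end{equation}
Call $k$ \emph{avoided} if the orbit is outside $U(R_k)$ for at least $T_k$
consecutive times in $[0,T]$. Thus $k_*$ is avoided. We distinguish two cases.

\textbf{1)} Suppose that the index $0$ is avoided, and let $t$ be the last of
the corresponding times. By Lemma~\ref{l.koebe}(3),
\[
   \sum_{i<t}\frac1{|x_i|\,|Df^{t-i}(x_i)|}
   \le C+CTr^{-C_1-1}e^{-\chi T_0}\le C.
\]
So Lemma~\ref{l.koebe}(2) applies to $B(x_t,\Lambda(r)r)$.

\textbf{2)} Otherwise there is $k<k_*$ that is not avoided, while $k+1$ is.
Consider at least $T_{k+1}$ consecutive times spent outside $U(R_{k+1})$.
During them Lemma~\ref{l.shell} applies to the returns to $U(R_k)$, and each
of these returns lasts at most $2T_k$.

By Lemma~\ref{l.gate}, a run of slow returns passes $\bar s$ within $N$ steps,
and then ends within $C\log M$ further steps. Its gate has size $s\ge R_k/K$,
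where $K=K(M)$. So Proposition~\ref{p.time} and~\eqref{e.Tk} give $Nq\le4T_k$
if $C_*$ is large. Hence a run lasts at most $CT_k\log M$, with $C$
independent of $M$.

Since $T_{k+1}\ge(M/K_1)^{1/2}T_k$, for large $M$ we find among these times
$t_0<\dots<t_Q$, each the end of a fast return, with $t_{i+1}-t_i\ge T_k$. By
Lemma~\ref{l.shell}(3) and~\eqref{e.Tk}, the derivative from $t_i$ to
$t_{i+1}$ is at least $r^{-1/4}$. Put $t=t_Q$. Then $B(3R_k)$ pulls back from
time $t$ to an interval around $x_{t_0}$ of length at most $Cr^{Q/4}$. As
$r^{Q/4}Tr^{-C_1-1}\le r$, Lemma~\ref{l.koebe}(2) lets us pull it back to
time $0$.

Let $H$ be the branch obtained. By Lemma~\ref{l.koebe}(1) we have
$|f^i(H(0))|\ge|x_i|/9$ for $i<t$. So $t$ is the first entry time of $H(0)$ to
$U(r/40)$. By Proposition~\ref{p.space}, $H$ extends to $B(R)$ with
$R=\max\{3R_k,\Lambda(r)r/40\}$. Since $|x_t|\le2R/3$, the assertion follows.
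\end{proof}

\subsection{Existence of the measure}\label{s.acip}

As in~\cite{ALV}, we pass to an induced map that need not be Markov, and use
the following theorem of Rychlik~\cite{Ry}. Let a map $G$ of a compact
interval into itself be a diffeomorphism on each of countably many disjoint
open intervals, whose union has full measure. Suppose that the function
$1/|DG|$, extended by zero off these intervals, has bounded variation and
supremum less than $1$. Then $G$ preserves a probability measure with bounded
density.

\begin{proof}[Proof of Theorem~\ref{t.exist}]
Let $r=2^{-j}$ with $j\ge j_0$ and $j_0$ large. For $x$ with
$r\le\|x\|\le2r$, take $t=t(x)$ from Proposition~\ref{p.growth}. Let
$W_x\ni x$ be the pull-back of $B(x_t,\Lambda(r)r/240)$. By
Lemma~\ref{l.koebe} we have $W_x\subset B(16r)\setminus\{0\}$ and
\[
   \sup_{W_x}\frac1{|Df^t|}\le\frac{C|W_x|}{\Lambda(r)r}.
\]
Choose a finite cover of $\{r\le\|x\|\le2r\}$ by intervals $W_x$, with
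multiplicity at most $2$. Shrink it to a partition into intervals, and let
$\sigma=t(x)$ on the piece that comes from $W_x$. Outside $V=U(2^{1-j_0})$ put
$\sigma=1$. This defines an induced map $F=f^\sigma$ of $X$. Summing over its
branches, we get
\[
   S\eqdef\sum\sup\frac1{|DF|}
   \le C+\sum_{j\ge j_0}\frac C{j(\log j)^{3/2}}<\infty.
\]
Since $\gamma>3$, we also have
\[
   \int_X\sigma\,dx\le C+C\sum_{j\ge j_0}j^{2-\gamma}<\infty.
\]

For large $j_0$ we have $|DF|\ge2/c$ on $V$, where $c\le1$ is the constant in
Lemma~\ref{l.scales}(1). So a first entry to $V$ followed by one step of $F$
expands by at least $2$. A long $F$-orbit contains either many such blocks or
a long stretch outside $V$. By Lemma~\ref{l.koebe}(3) there is thus $n$ such
that $G=F^n$ satisfies $|DG|\ge2$.

The sum of $\sup1/|DG|$ over the branches of $G$ is at most $S^n$. On each
branch $|DG|^{-1/2}$ is convex, because the Schwarzian derivative is negative.
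So $1/|DG|$ has variation at most $4S^n$. By Rychlik's theorem, $G$ preserves
a probability measure $\mu_0$ with bounded density.

We have $G=f^{\sigma_n}$ with $\sigma_n=\sum_{i<n}\sigma\circ F^i$. The image
of Lebesgue measure under $F$ has density at most $S$, so $\sigma_n$ is
integrable. Therefore
\[
   \sum_{i\ge0}f^i_*\big(\mu_0|_{\{\sigma_n>i\}}\big)
\]
is a finite, nonzero, absolutely continuous $f$-invariant measure.
\end{proof}

\subsection{Construction of the examples}\label{s.examples}

We treat the two parts of Theorem~\ref{t.example} together, putting
\[
   b(t)\eqdef(t+e)(\log(t+e))^\theta\ \text{ in case 1},\qquad
   b(t)\eqdef(t+e)^2\ \text{ in case 2}.
\]
In both cases $b$ increases and $t^{-1}\log b(t)$ decreases.

We use the following standard properties of a Misiurewicz parameter $\alpha$,
see~\cite{Mi,dMvS,NS}. All periodic orbits of $f_\alpha$ are repelling,
$\lambda_n(f_\alpha)$ grows exponentially, and the iterated preimages of $0$
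are dense in $I_\alpha$. In particular each function
$\alpha'\mapsto\lambda_n(f_{\alpha'})$ is continuous at $\alpha$.

\begin{proposition}\label{p.perturb}
Let $\alpha$ be a Misiurewicz parameter. There are Misiurewicz parameters
$\alpha_j\to\alpha$ and an integer $n_0$ such that, for every $\varepsilon>0$
and all large $j$, the map $f=f_{\alpha_j}$ has the following properties.
\begin{enumerate}
\item[a)] We have $\lambda_n(f)\ge b(n)$ for all $n\ge n_0$.
\item[b)] For some $n$ we have $|Df^n(f(0))|<\varepsilon$.
\item[c)] In case~1 there are $m\ge1$ and a compact set $Y$ in the interior of
$I_{\alpha_j}$ such that
\[
   |I_{\alpha_j}\setminus Y|<\varepsilon\qquad\text{and}\qquad
   \frac1m\sum_{i<m}|f^{-i}(Y)|<\varepsilon.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Constants may depend on $\alpha$, but not on $j$. Choose $\rho_0>0$ such that
$B(\rho_0)$ misses the orbit of $f_\alpha(0)$. Then $B(\rho_0)$ pulls back
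along every orbit of $f_\alpha$ that ends in it. Applying this to preimages of
$0$ near $0$ and using Lemma~\ref{l.koebe}, we see that periodic points of
$f_\alpha$ accumulate at $0$.

\medskip\noindent\textbf{1) Opening a gate.}
Let $p=f_\alpha^{m_0}(0)$ be periodic, and let $p(\alpha')$ be its
continuation. The analytic function
$\xi(\alpha')=f_{\alpha'}^{m_0}(0)-p(\alpha')$ is not identically zero, since
otherwise $0$ would be preperiodic for every parameter. So $\xi$ has constant
sign just to the right of $\alpha$. Take a preimage of $0$ near $p$, on the
side given by this sign. Let $H$ be the corresponding inverse branch on a
small interval $B(\rho)$. Let $\psi$ be the local inverse at $p$ of the second
iterate of the first return of $p$. All these maps depend analytically on
$\alpha'$ near $\alpha$.

For large $j$ consider the inverse branch
\[
   h=(f_{\alpha'}^{m_0-1})^{-1}\circ\psi^j\circ H\quad\text{on }B(\rho),
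\]
where the first inverse takes $p(\alpha')$ to a point near $f_{\alpha'}(0)$.
Let $q-1$ be its order, and put $s=|h'(0)|$. The sets
$f_{\alpha'}^i(h(B(\rho)))$ with $0\le i<q-1$ avoid a fixed neighborhood $V_0$
of $0$. We assume that $h$ is decreasing, the other case being its mirror
image. Fix $w\in(0,\rho/16)$ such that $w$ or $-w$ is periodic for $f_\alpha$,
and denote its continuation also by $w$. We shrink $V_0$ so that the orbit of
$w$ avoids it.

The function $\xi$ vanishes at $\alpha$ to finite order. So the critical value
crosses all of $h(B(\rho))$ as $\alpha'$ runs through an interval
$[\alpha,\alpha+Ce^{-cj}]$. On this interval $\log s$ has derivative $O(j)$.
Hence $s$ is comparable to its value $s_j$ at $\alpha$. We have
$q\asymp L\eqdef L(s_j)$. Fix $0<\zeta<1/2-\theta$, and put
\[
   N=\lceil L^\zeta/(s_jq)\rceil\ \text{ in case 1},\qquad
   N=\lceil L\rceil\ \text{ in case 2}.
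\]
In both cases $N\ge L$ and
\begin{equation}\label{e.budget}
   b(Nq)=o(\sqrt L/s)\quad\text{as }j\to\infty.
\end{equation}

Take a parameter subinterval on which $g(0)=h^{-1}(f_{\alpha'}(0))$ runs from
one end of $[0,\rho/8]$ to the other. There $|J|\asymp\sqrt s$. Extend $g$
continuously by the constant $\rho/4$ outside $J$. The $N$-th iterate of $0$
under this extension equals $0$ at one end of the subinterval and $\rho/4$ at
the other. So there is a parameter $\alpha_j$ with $g^N(0)=w$, and it is a
Misiurewicz parameter. The orbit of $0$ under $g$ increases until it leaves
$J$, so $g$ is a gate. From now on $f=f_{\alpha_j}$, and $g$ is again defined
only on $J$.

By Lemma~\ref{l.gate}(2), at most $C\log L$ of the points $g(0),\dots,g^N(0)$
exceed $\bar s$. Hence $g(0)\le\bar s$, and $\omega(g^{i+1}(0))\le Cs/N$ for
some $i<N$. By the chain rule and Lemma~\ref{l.gate},
\[
   |Df^{iq}(f(0))|\asymp Dg^i(g(0))\le C/N.
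\]
This proves~b).

\medskip\noindent\textbf{2) Orbits starting near the critical point.}
Suppose that $y_0,\dots,y_{m-1}\notin V_0$, that $d=|y'-y_0|>0$, and that
$d|Df^m(y_0)|\ge c$. Then there is $t$ with
\begin{equation}\label{e.bind}
   t\le C+C\log^+(1/d)\qquad\text{and}\qquad|Df^t(y')|\ge c/d.
\end{equation}
Indeed, take the first $t$ at which $d|Df^t(y_0)|$ exceeds a small constant,
and apply parts~2 and~3 of Lemma~\ref{l.koebe}.

We claim that for $0<|x|<\rho$ there are $t',t''\ge0$ such that
$D=|Df^{t'+t''}(x)|$ satisfies $t''\le C+C\log^+D$, and one of the following
holds:
\begin{enumerate}
\item[(i)] $t'=0$ and $D\ge c/|x|$;
\item[(ii)] $D\ge E_j\,b(t')$, where $E_j\to\infty$ does not depend on $x$,
and $f^i(x)\ne x$ for $0<i<t'$.
\end{enumerate}
In~(ii) the time $t'$ will be that of an iterate $g^m(x)$. The last assertion
then holds because the iterates under $g$ exceed $|x|$, and the intermediate
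points avoid $V_0$. For the derivatives we may assume $x>0$.

If $x\notin J$, then $x^2\ge cs$. Applying~\eqref{e.bind} with $y_0=f(0)$,
$y'=f(x)$, and $m=q-1$ gives~(i).

Let $x^*\in(0,g(0))$ satisfy $g^N(x^*)=2w$. For $0<x\le x^*$,
Lemma~\ref{l.gate} gives
\[
   Dg^N(x)\asymp xL/s^2\qquad\text{and}\qquad d\eqdef g^N(x)-w\asymp x^2L/s^2.
\]
In particular $x^*\asymp s/\sqrt L$. Put $t'=Nq$, and apply~\eqref{e.bind}
with $y_0=w$ and $y'=g^N(x)$. We obtain $D\ge c/x\ge c\sqrt L/s$ and
$t''\le C\log(1/x)$. By~\eqref{e.budget} this gives~(ii).

Finally, let $x\in J$ with $x>x^*$. Let $m\le N$ be the first integer with
$y=g^m(x)\notin J$, and put $t'=mq$. Then $\omega(y)\asymp yL$. Applying~(i)
to $y$ gives $t''\le CL$ and $D\ge c\,Dg^m(x)/y$. If $x\le\bar s$, then
Lemma~\ref{l.gate} gives
\[
   D\ge c\min\{1,x/s\}\,L/s\ge c\sqrt L/s,
\]
and we use~\eqref{e.budget}. If $x>\bar s$, it gives
$D\ge c/x\ge c/\sqrt s$ and $t'\le CL^2$. In both cases (ii) holds, and the
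claim is proved.

\medskip\noindent\textbf{3) Multipliers.}
By the choice of $\rho_0$ and Lemma~\ref{l.koebe}, every orbit of $f_\alpha$
ending in $B(\rho_0/2)$ has derivative at least some constant $c_2>0$. Fix
$\delta>0$ so small that $|x|<\delta$ implies $c_2D\ge4$ in~(i). Choose $t_1$
such that, for parameters near $\alpha$, every orbit avoiding $B(\delta)$ for
$t_1$ steps expands by at least $2$. By continuity, for large $j$ every orbit
of $f$ that enters $B(\delta)$ in fewer than $t_1$ steps has derivative at
least $c_2/2$ at that moment.

Let $x$ be a periodic point of $f$ of least period $n$. Follow its orbit for
$t_1$ steps, or until it enters $B(\delta)$ if that happens earlier. In the
latter case continue as in Step~2. For large $j$ this gives a time
$t=t'+t''\ge1$ such that $D=|Df^t(x)|$ satisfies
\[
   D\ge2,\qquad t''\le C_2\log D,\qquad t'\le n,\qquad
   D\ge2b(t')\ \text{ if }t'>0.
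\]
Put $\chi_n=n^{-1}\log b(n)$. There is $n_1$, independent of $j$, such that
$C_2\chi_n\log(2b(n))\le\log2$ for $n\ge n_1$. For such $n$ we have
$\log D\ge\chi_nt$. This is clear if $t'=0$, and otherwise
\[
   \log D-\chi_nt''\ge(1-C_2\chi_n)\log(2b(t'))\ge\log b(t')\ge\chi_nt'.
\]
Repeating this along the orbit, we see that its Lyapunov exponent is at least
$\chi_n$. Orbits of period less than $n_1$ continue those of $f_\alpha$, so
their exponents have a positive lower bound independent of $j$. Since $\chi_n$
decreases to $0$, this proves~a).

\medskip\noindent\textbf{4) Escape of mass.}
For the parameter $\alpha$, take the orbits of $h(0)$ and $h(w)$ for all large
$j$, and let $P$ be the closure of their union. These orbits accumulate only
on the finite critical orbit of $f_\alpha$, so $P$ is countable. The critical
orbit of $f_{\alpha_j}$ lies within distance $o(1)$ of $P$. Let $Y$ be a
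finite union of nondegenerate compact intervals in the interior of $I_\alpha$,
disjoint from $P$, with $|I_\alpha\setminus Y|<\varepsilon/2$.

Let $Y'$ be one of these intervals, and put $Z=B(g(0))$. For large $j$ a fixed
neighborhood of $Y'$ misses the critical orbit. So all the components of
$f^{-i}(Y')$, $i\ge0$, are mapped onto $Y'$ with uniformly bounded distortion.
The interior of $Y'$ contains a point mapped to $0$ by some iterate
$f_\alpha^k$. Hence $f^k$ maps a subinterval of $Y'$ of length at least $cs$
into $Z$. Therefore
\[
   |f^{-i}(Y')|\le Cs^{-1}|f^{-i-k}(Z)|\quad\text{for all }i\ge0.
\]
For $x\in Z$ and $1\le i<N$ we have $g^i(0)\le g^i(x)<g^{i+1}(0)$. So no point
of $Z$ returns to $Z$ before time $m=(N-1)q$, and the sets $f^{-i-k}(Z)$ with
$0\le i<m$ are disjoint. In case~1 we conclude that
\[
   \frac1m\sum_{i<m}|f^{-i}(Y)|\le\frac{C(Y)}{sm}\le C(Y)L^{-\zeta},
\]
which tends to $0$. This proves~c).
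\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.example}]
Given a Misiurewicz parameter, choose $c\in(0,1)$ such that it satisfies
$\lambda_n>c\,b(n)$ for all $n$. Let $\mathcal G$ be the set of all
Misiurewicz parameters with this property. If $\alpha\in\mathcal G$, then the
parameters $\alpha_j$ of Proposition~\ref{p.perturb} belong to $\mathcal G$
for large $j$. This follows from~a) and from the continuity of $\lambda_n$ at
$\alpha$ for $n<n_0$.

For fixed $\varepsilon$, properties b) and~c) are open in the parameter.
For~c) this holds because the measure of the preimage of a compact set is
upper semicontinuous. So, inside the given neighborhood, we can choose nested
compact intervals $\Omega_k$, each with a point of $\mathcal G$ in its
interior, with the following property. Every parameter in $\Omega_k$ satisfies
$\lambda_n>c\,b(n)$ for $n\le k$, and satisfies b) and~c) with
$\varepsilon=1/k$.

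Let $\alpha\in\bigcap_k\Omega_k$ and $f=f_\alpha$. Then
$\lambda_n(f)>c\,b(n)$ for all $n$. In particular $0$ is not periodic, so the
numbers $|Df^n(f(0))|$ are positive. By~b) their infimum is $0$, and hence so
is their lower limit. This proves part~2.

In case~1, let $Y_k$ and $m_k$ be given by~c), and suppose that $\mu$ is an
acip. The functions $m_k^{-1}\sum_{i<m_k}1_{Y_k}\circ f^i$ take values in
$[0,1]$ and tend to $0$ in $L^1$ of Lebesgue measure. So their
$\mu$-integrals, which equal $\mu(Y_k)$, tend to $0$. But
$\mu(I_\alpha\setminus Y_k)\to0$ as well, by absolute continuity. This
contradiction proves part~1.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALV} V. Ara\'ujo, S. Luzzatto, and M. Viana, \emph{Invariant measures
for interval maps with critical points and singularities}, Adv. Math.
\textbf{221} (2009), 1428--1444.

\bibitem{Br} H. Bruin, \emph{Topological conditions for the existence of
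invariant measures for unimodal maps}, Ergodic Theory Dynam. Systems
\textbf{14} (1994), 433--451.

\bibitem{BRSS} H. Bruin, J. Rivera-Letelier, W. Shen, and S. van Strien,
\emph{Large derivatives, backward contraction and invariant densities for
interval maps}, Invent. Math. \textbf{172} (2008), 509--533.

\bibitem{BSS} H. Bruin, W. Shen, and S. van Strien, \emph{Invariant measures
exist without a growth condition}, Comm. Math. Phys. \textbf{241} (2003),
287--306.

\bibitem{BT} H. Bruin and M. Todd, \emph{Complex maps without invariant
densities}, Nonlinearity \textbf{19} (2006), arXiv:math/0606677.

\bibitem{CE} P. Collet and J.-P. Eckmann, \emph{Positive Liapunov exponents
and absolute continuity for maps of the interval}, Ergodic Theory Dynam.
Systems \textbf{3} (1983), 13--46.

\bibitem{HK} F. Hofbauer and G. Keller, \emph{Quadratic maps without
asymptotic measure}, Comm. Math. Phys. \textbf{127} (1990), 319--337.

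\bibitem{Jo} S. Johnson, \emph{Singular measures without restrictive
intervals}, Comm. Math. Phys. \textbf{110} (1987), 185--190.

\bibitem{Ke} G. Keller, \emph{Exponents, attractors and Hopf decompositions
for interval maps}, Ergodic Theory Dynam. Systems \textbf{10} (1990),
717--744.

\bibitem{dMvS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics},
Springer, Berlin, 1993.

\bibitem{Mi} M. Misiurewicz, \emph{Absolutely continuous measures for certain
maps of an interval}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{53}
(1981), 17--51.

\bibitem{NS} T. Nowicki and D. Sands, \emph{Non-uniform hyperbolicity and
universal bounds for S-unimodal maps}, Invent. Math. \textbf{132} (1998),
633--680.

\bibitem{NvS} T. Nowicki and S. van Strien, \emph{Invariant measures exist
under a summability condition for unimodal maps}, Invent. Math. \textbf{105}
(1991), 123--136.

\bibitem{Pr} F. Przytycki, \emph{Iterations of holomorphic Collet--Eckmann
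maps: conformal and invariant measures}, Trans. Amer. Math. Soc. \textbf{350}
(1998), 717--742.

\bibitem{RL} J. Rivera-Letelier, \emph{Asymptotic expansion of smooth interval
maps}, Ast\'erisque \textbf{416} (2020), arXiv:1204.3071.

\bibitem{Ry} M. Rychlik, \emph{Bounded variation and invariant measures},
Studia Math. \textbf{76} (1983), 69--80.

\end{thebibliography}

\end{document}
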